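\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\bP}{\boldsymbol\Psi}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ty}{\mathsf t}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Random waves in polynomially short windows]{Random waves in polynomially short spectral windows on hyperbolic surfaces}
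\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Riemannian random waves on an arbitrary closed hyperbolic surface, in spectral windows that are too short for the pointwise Weyl law to apply. We prove that a Gaussian combination of any $\la^{1/3+\e}$ eigenfunctions with frequencies in $[\la,\la+1]$ has, with overwhelming probability, at least $c\la^2$ nodal domains. Moreover, it reproduces every planar Helmholtz solution near a positive proportion of the points. For almost all windows of width $\la^{-2/3+\e}$, each local limit is the sum of a fixed nonzero multiple of Berry's field and an independent Gaussian wave.

No arithmetic structure, symmetry or genericity is assumed. Previously, the local structure of random waves was known for windows of width down to $1/\log\la$, and the remainder in the pointwise Weyl law is provably too large to treat widths below $\la^{-1/2}$. Instead of computing the covariance, we bound it from below, combining an uncertainty principle for hyperbolic dynamics with a Kakeya-type estimate.
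\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Notations}
We use the following conventions throughout.
\begin{enumerate}[(i)]
\item $M=\Gamma\backslash\mathbb H^2$ is a closed, connected, oriented hyperbolic surface, and $X=\Gamma\backslash \mathrm{PSL}_2(\R)$ is its unit tangent bundle. Both carry their natural probability measures; that of $X$ is written $dg$.
\item We fix $\e>0$. The relation $A\lesssim B$ means $A\le CB$, where $C$ may depend on $M$, on $\e$ and on other fixed parameters, but not on the frequency $\la$ or on the chosen eigenfunctions. Limits are taken as $\la\to\infty$.
\item For two real kernels on $\R^2$, we write $K\succeq K'$ if $K-K'$ is positive semidefinite. The closed disc of radius $R$ about $0\in\R^2$ is $B_R$.
\end{enumerate}

\subsection{Main result on nodal domains}
\subsubsection{The random wave of a family}
A \emph{family of frequency $\la$} is an orthonormal set of real eigenfunctions $\f_1,\dots,\f_m$ on $M$, with $\Delta\f_j=-\la_j^2\f_j$ and $\la_j\in[\la,\la+1]$. Its \emph{random wave} is
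\begin{equation}
f=\frac1{\sqrt m}\sum_{j=1}^m\gamma_j\f_j ,
\end{equation}
where the $\gamma_j$ are independent standard Gaussians. Taking all the eigenfunctions with frequency in a given interval, we obtain the Riemannian random waves of \cite{Zel09,ST25}. The interval $[\la,\la+1]$ contains $\asymp\la$ frequencies. Berry's conjecture \cite{Berry} concerns the opposite extreme, $m=1$.

A point $g\in X$ is an orthonormal frame of $M$, so it defines normal coordinates $\exp_g\colon\R^2\to M$. We observe $f$ at the scale of the wavelength:
\begin{equation}
f_g(y):=f\big(\exp_g(y/\la)\big),\qquad K_g(y,y'):=\E\{f_g(y)f_g(y')\}.
\end{equation}

\subsubsection{Main result 1: Courant's order}
\begin{theorem}\label{thm:nodal}
There is $c=c(M,\e)>0$ with the following property. For all large $\la$, and for every family of frequency $\la$ with $m\ge\la^{1/3+\e}$,
\begin{equation}\label{eq:courant}
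\PP\{f\text{ has at least $c\la^2$ nodal domains}\}\ge1-e^{-cm}.
\end{equation}
More generally, let $\psi$ be any real solution of $\Delta\psi+\psi=0$ on $\R^2$, and fix $R,\delta>0$ and $k\in\mathbb N$. There is $c'>0$ such that, for all large $\la$ and every such family, with probability at least $1-e^{-c'm}$ the set
\begin{equation}\label{eq:inverse}
\{g\in X:\ \|f_g-\psi\|_{C^k(B_R)}<\delta\}
\end{equation}
has measure at least $c'$.
\end{theorem}

The order $\la^2$ is that of Courant's upper bound for an eigenfunction. By the second statement, every bounded configuration of regular nodal curves of a Helmholtz solution appears in the nodal set of $f$ at least a constant times $\la^2$ times. Applying \eqref{eq:courant} inside one eigenspace gives a statement about true eigenfunctions.

\begin{corollary}
On every closed hyperbolic surface as above, either the multiplicity of each large eigenvalue $\la^2$ is less than $\la^{1/3+\e}$, or there is a sequence of eigenfunctions with $\la\to\infty$ and at least $c\la^2$ nodal domains.
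\end{corollary}

\subsection{Local limits}
\subsubsection{Main result 2: a lower bound for the covariance}
Consider a sequence of families with $\la\to\infty$, and choose $g\in X$ uniformly at random. The pairs $(g,K_g)$ are tight in $X\times C^\infty(\R^2\times\R^2)$, see \eqref{eq:sob}. A limit in law $(g,K)$ along a subsequence is called a \emph{local limit}. We say that the sequence \emph{equidistributes} if the averages over $j$ of the microlocal lifts of the $\f_j$ converge weakly to $dg$.

\begin{theorem}\label{thm:limit}
There is $c=c(M,\e)>0$ such that the following holds for every local limit $(g,K)$ of families with $m\ge\la^{1/3+\e}$.
\begin{enumerate}[(a)]
\item There is a measurable family $(\nu_g)_{g\in X}$ of finite non-atomic measures on $S^1$, with $\int_X\nu_g(S^1)\,dg\ge c$, such that almost surely
\[
K(y,y')\succeq\int_{S^1}\cos\big(\xi\cdot(y-y')\big)\,\nu_g(d\xi).
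\]
\item If the sequence equidistributes, then almost surely $K(y,y')\succeq c\,J_0(|y-y'|)$.
\end{enumerate}
\end{theorem}

Berry's field is the Gaussian field with covariance $J_0(|y-y'|)$. In case (b), therefore, the limiting field at almost every point is $\sqrt c$ times Berry's field plus an independent Gaussian wave.

\subsubsection{Short spectral windows}
\begin{corollary}\label{cor:windows}
Fix $0<\beta<2/3$. Cut $[1,\infty)$ into windows $[t_n,t_{n+1})$, with $t_1=1$ and $t_{n+1}=t_n+t_n^{-\beta}$. There is a set of windows, containing a density-one subset of the spectrum, along which the Riemannian random waves satisfy the conclusions of Theorem~\ref{thm:nodal} and of Theorem~\ref{thm:limit}(b).
\end{corollary}

\begin{remark}
These results fall short of Berry's law. We do not show that the independent summand is itself a multiple of Berry's field. Hence we obtain no asymptotic formula for the nodal length or the nodal count. We prove nothing for $m=1$, and we have no reason to think that the exponent $1/3$ is optimal.
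\end{remark}

\subsection{The method}
We attach to the family a probability measure $\mu$ on $X$, which resolves phase space down to the scale $\la^{-1/2}$. Roughly speaking, a geodesic segment is \emph{light} if for all $\delta$ the $\delta$-tube around it has mass at most $\delta^{1+\eta}$, where $\eta>0$ is small and fixed.

In Section~\ref{sec:light} we show that light segments carry a positive part of $\mu$. If they did not, the $m$ wave packets of the family would be nearly fixed by an operator that propagates them along orbits made mostly of heavy segments. A covering argument shows that such orbits occupy a fraction about $\la^{-2/3}$ of all orbits of length $2\log\la$. The squared Hilbert--Schmidt norm of the operator is then about $\la\cdot\la^{-2/3}$, which is less than $m$.

In Section~\ref{sec:cov} we show that the light part contributes to $K_g$ a term that does not oscillate with $g$ at any small scale. The remaining part is only known to be positive semidefinite, which is all we need.

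\section{Motivations and examples}
\subsection{Motivating example: shrinking the window}
The nodal statistics of a random wave are usually computed from the asymptotics of its covariance. For instance, the chaos decomposition of Stecconi and Todino \cite{ST25} holds for any field with non-degenerate first jet, and its error terms are governed by the distance between the Adler--Taylor metric and a multiple of the given one. For random waves, this information comes from the pointwise Weyl law. In negative curvature the remainder is $O(\la/\log\la)$ \cite{Berard,Keeler,CG}, so the covariance is known when the width of the window is large compared with $1/\log\la$. In \cite{ST26} this is used to bound the variance of the nodal volume for windows of width one; that paper also points out the scarcity of results for shorter windows.

No improvement of the Weyl law could give Corollary~\ref{cor:windows} in this way. Indeed, Jakobson and Polterovich \cite{JP} proved that the pointwise remainder on a negatively curved surface is not $O(\la^{1/2})$, whereas the main term for a window of width $\la^{-\beta}$ has order $\la^{1-\beta}$.

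Theorem~\ref{thm:limit}(b) gives a substitute. It bounds the covariance of $(f,\la^{-1}df)$ from below outside a set of area $o(1)$. Together with Markov's inequality, it shows that along the windows of Corollary~\ref{cor:windows}, the Adler--Taylor metric is comparable to $\la^2$ times the hyperbolic metric outside a set of arbitrarily small area.

\subsection{Benchmark example: the flat torus}
Curvature is essential. On $\R^2/2\pi\mathbb Z^2$, for each integer $|j|\le\la^{1-\e}$ choose an integer $k>0$ with $|(k,j)|\in[\la,\la+1]$, and take the corresponding sines and cosines. This family has $\asymp\la^{1-\e}$ elements. Its local limit is a single plane wave with random amplitude and phase, so both \eqref{eq:inverse} and Theorem~\ref{thm:limit} fail.

\subsection{Related results}
When the local limit is known, the number of nodal domains of a random wave is given by the theory of Nazarov and Sodin \cite{NS}; for the topology of the nodal set see \cite{SW}. Berry's conjecture was formulated in terms of local limits in \cite{ABL,Ing}, and \cite{Ing} derives lower bounds for nodal counts from such limits. For individual eigenfunctions on hyperbolic surfaces, the available lower bounds on the nodal count use symmetry or arithmetic, see \cite{GRS,JZ,Zenz}. Quantum ergodicity \cite{Zel87} on general negatively curved manifolds is known down to logarithmic scales \cite{Han,HR}, far above the wavelength.

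The proofs build on several existing ideas. Section~\ref{sec:light} is modelled on the entropy bounds of Anantharaman \cite{Ana} and Anantharaman--Nonnenmacher \cite{AN}, and on the use of controlled words by Dyatlov and Jin \cite{DJ}. Its wave packets are a variant of the microlocal lifts of \cite{Zel87,Wol}; see \cite{FT} for the related use of wave packets with transfer operators. Section~\ref{sec:cov} may be viewed as a quantum version of the theorem of Ledrappier and Lindenstrauss \cite{LL}, by which invariant measures of dimension greater than two have absolutely continuous projections to the surface. It uses velocity averaging \cite{GLPS} and a form of the C\'ordoba--Fefferman orthogonality, which was applied to eigenfunctions in \cite{Bou,BS}. Apart from standard facts on $\mathrm{PSL}_2(\R)$, on the geodesic flow and on Gaussian measures, and the quantum ergodicity theorem, everything we need is proved below.

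\section{Wave packets}
\subsection{The group}
In the Lie algebra of $G=\mathrm{PSL}_2(\R)$, let
\[
H=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\quad
U_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
U_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
H^\perp=\frac{U_++U_-}2,\quad\Theta=\frac{U_+-U_-}2 .
\]
Put $a_t=e^{tH}$, $n^\pm_s=e^{sU_\pm}$ and $k_\theta=e^{\theta\Theta}$. The geodesic flow is $g\mapsto ga_t$, and $a_{-t}n^\pm_sa_t=n^\pm_{se^{\mp t}}$. We write $R(h)F(g)=F(gh)$, and we view the Lie algebra as acting by vector fields on $X$. The Casimir operator
\[
\Omega=H^2+(H^\perp)^2-\Theta^2=H^2+\tfrac12(U_+U_-+U_-U_+)
\]
equals $\Delta$ on functions on $M$. We give $X$ the metric for which $H,H^\perp,\Theta$ are orthonormal. Its Laplacian is $\Omega+2\Theta^2$. The projection onto functions of weight $k$ is $P_k=\frac1{2\pi}\int e^{-ik\theta}R(k_\theta)\,d\theta$. We shall use the boxes
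\[
Q(C,\delta)=\{a_tn^+_sn^-_u:\ |t|\le C,\ |s|,|u|\le C\delta\}.
\]

The space $L^2(X)$ is a discrete sum of irreducible representations $\pi$. On each of them, $\Omega$ is a scalar $-\kappa_\pi$. If $\kappa_\pi>1/4$, then $\pi$ has an orthonormal basis $(e_k)_{k\in\mathbb Z}$, with $e_k$ of weight $k$, such that
\begin{equation}\label{eq:ladder}
(H+iH^\perp)e_k=ic_ke_{k+1},\qquad(H-iH^\perp)e_{k+1}=ic_ke_k,\qquad c_k=\sqrt{\kappa_\pi+k(k+1)}.
\end{equation}

\subsection{The lift of a family}
The $\f_j$ generate mutually orthogonal representations $\pi_j$, with bases $e_{j,k}$ and $e_{j,0}=\f_j$. Let $r_j=(\la_j^2-\frac14)^{1/2}=\la+O(1)$. We realize $\pi_j$ on $L^2(\R)$ by
\[
U_-=-\partial_x,\quad H=x\partial_x+\tfrac12+ir_j,\quad U_+=x^2\partial_x+(1+2ir_j)x,\quad \f_j=\pi^{-1/2}(1+x^2)^{-1/2-ir_j}.
\]
For $\xi\in L^2(\R)$, let $\iota_j\xi\in L^2(X)$ correspond to $\la^{1/4}\xi(\sqrt\la\,x)$. Fix a smooth function $\chi$, positive on $(-1,1)$ and zero elsewhere, with $\int\chi=\int\chi^2=1$. Define
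\[
\Psi_j=\iota_j\chi,\qquad\bP=m^{-1/2}(\Psi_1,\dots,\Psi_m)\colon X\to\mathbb C^m,\qquad\mu=|\bP|^2dg .
\]
The $\Psi_j$ are orthonormal, and $\mu$ is a probability measure. Consider the operators
\[
D_0=H-i\la,\qquad D_\pm=\la^{-1/2}U_\pm .
\]
A \emph{word} $D$ is a possibly empty product of them, and $|D|$ is its length. On the profile $\xi(y)$, they act by
\begin{equation}\label{eq:profile}
D_-=-\partial_y,\qquad D_0=y\partial_y+\tfrac12+i(r_j-\la),\qquad D_+=\la^{-1}\big(y^2\partial_y+(1+2ir_j)y\big).
\end{equation}
Hence $\|D\Psi_j\|\lesssim1$ for each fixed word. For each fixed $k$ we also have, uniformly in $j$,
\begin{equation}\label{eq:theta}
\langle\Psi_j,e_{j,k}\rangle=\la^{-1/4}(\vartheta+o(1)),\qquad\vartheta:=\pi^{-1/2}\int\chi(y)e^{iy^2}dy\ne0 .
\end{equation}
For $k=0$ this is a direct computation. Since $(H\pm iH^\perp)\Psi_j=i\la\Psi_j+O(\sqrt\la)$ in $L^2$, \eqref{eq:ladder} shows that consecutive coefficients differ by $O(\la^{-1/2})$, which gives the general case.

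\begin{lemma}\label{lem:inv}
For every Lipschitz function $a$ on $X$ and every $t\in\R$,
\[
\Big|\int R(a_t)a\,d\mu-\int a\,d\mu\Big|\lesssim e^{|t|}\la^{-1/2}\Lip(a).
\]
\end{lemma}
\begin{proof}
We may assume that $a$ is real. Integrating by parts in $\operatorname{Im}\int a\,(\Omega\Psi_j)\overline{\Psi_j}=0$ gives
\[
\operatorname{Im}\int\Big(Ha\,H\Psi_j+\tfrac12U_+a\,U_-\Psi_j+\tfrac12U_-a\,U_+\Psi_j\Big)\overline{\Psi_j}=0 .
\]
Thus $|\int Ha\,d\mu|\lesssim\la^{-1/2}\Lip(a)$. Apply this to $R(a_s)a$, whose Lipschitz constant is $\lesssim e^{|s|}\Lip(a)$, and integrate in $s$.
\end{proof}

\subsection{A bounded propagator}
Set $\|F\|_*=\|F\|+\|D_0F\|+\|D_+F\|+\|D_-F\|$. For $1\le e^\tau\le\la$, define
\[
\mathsf BF(g)=e^{\tau/2}\int\sqrt\la\,\chi(\sqrt\la\,x)\,F(gn^-_xa_\tau)\,dx .
\]
The following commutator estimate is the uncertainty principle that we need.

\begin{lemma}\label{lem:comm}
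We have $\|\mathsf BF\|^2\lesssim\|F\|\,\|F\|_*$, uniformly in $\tau$.
\end{lemma}
\begin{proof}
Let $R_s=R(n_s^-)$ and $\phi(s)=\langle R_sF,F\rangle$. Put $z=e^\tau\la^{-1/2}$, and let $\chi_z(s)=z^{-1}\chi_1(s/z)$, where $\chi_1$ is the autocorrelation of $\chi$. Then $\|\mathsf BF\|^2=e^\tau\int\chi_z\phi$. From $R_sU_+=(U_+-2sH-s^2U_-)R_s$ we get
\[
2i\la s\,\phi(s)=-\langle R_sU_+F,F\rangle-\langle R_sF,U_+F\rangle+2s\langle R_sF,D_0F\rangle-s^2\phi'(s).
\]
Multiply by $\chi_z(s)/s$ and integrate in the principal value sense. The Fourier transform of $\mathrm{p.v.}\,\chi_z(s)/s$ is $O(1/z)$. By the spectral theorem, the operator $\mathrm{p.v.}\!\int s^{-1}\chi_z(s)R_s\,ds$ therefore has norm $O(1/z)$. Integrating the last term by parts, we obtain
\[
\la\int\chi_z\phi\lesssim\|F\|\big(z^{-1}\|U_+F\|+\|D_0F\|+\|F\|\big).
\]
It remains to multiply by $e^\tau/\la\le1$.
\end{proof}

For $0<\sigma\le1$, a \emph{step of size $\sigma$} is the random group element
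\begin{equation}\label{eq:step}
\omega=n^-_x\,a_{\tau+t}\,n^+_s\,n^-_u,
\end{equation}
where $\sqrt\la\,x$, $t/\sigma$, $\sqrt\la\,s/\sigma$ and $\sqrt\la\,u/\sigma$ are independent with density $\chi$. Define
\[
T_\sigma F(g)=e^{\tau/2}\,\E\{e^{-i\la t}F(g\omega)\}.
\]

\begin{proposition}\label{prop:T}
The norm of $T_\sigma$ on $L^2(X)$ is bounded by a constant depending only on $\sigma$. Moreover, uniformly in $\sigma$,
\[
\|T_\sigma\Psi_j-e^{ir_j\tau}\Psi_j\|\lesssim\sqrt\sigma+e^{-\tau}.
\]
\end{proposition}
\begin{proof}
Write $T_\sigma=\mathsf BS$, where $S=\E\{e^{-i\la t}R(h)\}$ and $h=a_tn_s^+n_u^-$. In the coordinates $(t,s,u)$, the right-invariant vector fields of $H,U_+,U_-$ are
\begin{equation}\label{eq:right}
\partial_t,\qquad e^{-t}\partial_s,\qquad e^t(\partial_u+s^2\partial_s-2s\partial_t).
\end{equation}
Integration by parts gives $\|SF\|_*\le C_\sigma\|F\|$. With Lemma~\ref{lem:comm}, this proves the first claim.

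Conjugation by $h$ sends each of $D_0,D_\pm$ to a combination of $1,D_0,D_\pm$ with bounded coefficients. Hence $\|S\Psi_j\|_*\lesssim1$ uniformly in $\sigma$. Clearly $\|S\Psi_j-\Psi_j\|\lesssim\sigma$, so Lemma~\ref{lem:comm} gives $\|\mathsf B(S\Psi_j-\Psi_j)\|\lesssim\sqrt\sigma$.

Finally, in the model on $\R$, $R(n^-_s)$ is a translation and $R(a_\tau)v(x)=e^{(1/2+ir_j)\tau}v(e^\tau x)$. Therefore
\[
\mathsf B\Psi_j=e^{ir_j\tau}\,\iota_j\big(\chi*e^\tau\chi(e^\tau\,\cdot)\big)=e^{ir_j\tau}\Psi_j+O(e^{-\tau}).\qedhere
\]
\end{proof}

\section{The mass of the light geodesics}\label{sec:light}
\subsection{Light points}
To control derivatives along with $\bP$ itself, we use the majorant
\[
w(g)=\int_\R e^{-|t|}\sum_{|D|\le8}\Big(|D\bP(ga_t)|^2+|D\bP(ga_tk_\pi)|^2\Big)dt .
\]
By construction,
\begin{equation}\label{eq:w1}
\int w\,dg\lesssim1,\qquad w(ga_t)\le e^{|t|}w(g),\qquad w(gk_\pi)=w(g).
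\end{equation}
Apply the Sobolev inequality to $e^{-i\la t}D\bP(ga_t)$ in the variable $t$, and to $e^{-i\la t}D\bP(ga_tn^+_sn^-_u)$ in the variables $(t,\sqrt\la s,\sqrt\la u)$. This yields
\begin{equation}\label{eq:w2}
|D\bP|^2\lesssim w\quad(|D|\le7),\qquad|D\bP(g)|^2\lesssim\la\int_{Q(1,\la^{-1/2})}w(gh)\,dh\quad(|D|\le5).
\end{equation}

For an interval $I$, let $d_I(g,g')=\max_{t\in I}\operatorname{dist}(ga_t,g'a_t)$, and put $d_\ell=d_{[-\ell,\ell]}$. We fix $r_0>0$ so small that the following standard facts hold.
\begin{itemize}
\item A $d_I$-ball of radius $20r_0$ has measure $\lesssim e^{-|I|}$.
\item The space $X$ can be covered by $\lesssim e^{|I|}$ such balls of radius $r_0$.
\item For some fixed $c>0$, the $d_\ell$-ball of radius $r_0$ about $g$ contains $gQ(c,e^{-\ell})$.
\end{itemize}

We shall choose a small $\eta\in(0,1)$, a large integer $\ell_0$ and a large even integer $p\ge16/\eta$, depending only on $M$ and $\e$. Set
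\[
\tau=\lfloor p^{-1}\log\la\rfloor,\qquad L=(p/2-2)\tau .
\]
Then $e^{p\tau}\asymp\la$ and $e^{L+\tau}=o(\sqrt\la)$.

\begin{definition}
Let $\ell\in[\ell_0,L]$ be an integer. A point $g\in X$ is \emph{$\ell$-heavy} if
\[
\int_{\{d_\ell(g,\cdot)<r_0\}}w>e^{-(1+\eta)\ell}.
\]
It is \emph{light} if it is not $\ell$-heavy for any such $\ell$. The set of light points is $\cL$.
\end{definition}

\begin{proposition}\label{prop:light}
The parameters can be chosen so that $\mu(\cL)\ge c(M,\e)>0$ for all large $\la$ and all families with $m\ge\la^{1/3+\e}$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:light}}
\subsubsection{Constraints}
Let $\mathcal P_\ell$ be a maximal $2r_0$-separated set of $\ell$-heavy points for the metric $d_\ell$. By \eqref{eq:w1},
\[
\#\mathcal P_\ell\lesssim e^{(1+\eta)\ell}.
\]
Call $\ell$ a \emph{radius at $g$} if $d_\ell(g,\mathcal P_\ell)\le3r_0$. Composing $\min_\ell d_\ell(\cdot,\mathcal P_\ell)$ with a cutoff gives a function $X\to[0,1]$ with Lipschitz constant $\lesssim e^L$. It equals $1$ outside $\cL$ and vanishes at the points without a radius. By Lemma~\ref{lem:inv},
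\[
\mu\{g:\ ga_t\text{ has no radius}\}\le\mu(\cL)+o(1),\qquad0\le t\le\tau .
\]
Let $Y$ be the set of $g$ such that $ga_t$ has a radius for all but at most $\eta\tau$ of the integers $t\in[0,\tau)$. By Markov's inequality,
\begin{equation}\label{eq:Y}
\mu(X\setminus Y)\le\eta^{-1}\mu(\cL)+o(1).
\end{equation}
The \emph{type} of $g\in Y$ is $\lceil\ell/\tau\rceil$, where $\ell$ is the largest radius at any of these points $ga_t$. It lies in $\{1,\dots,p/2-2\}$. Let $Y_\ty$ be the set of points of type $\ty$.

\subsubsection{The constrained propagator}
Put $q=p^2+2p$, and let $T_i=T_{\sigma_i}$ with $\sigma_1,\dots,\sigma_q$ to be chosen. Define
\[
\mathcal Z=\one_YT_1\one_YT_2\cdots\one_YT_q\one_Y .
\]
Let $\mathsf U$ be the unitary matrix $\operatorname{diag}(e^{ir_j\tau})$. It commutes with all these operators, which act on $\bP$ componentwise. Telescoping gives
\[
\|\mathcal Z\bP-\mathsf U^q\bP\|\le\sum_{i=1}^q\|T_1\|\cdots\|T_{i-1}\|\,\|T_i\bP-\mathsf U\bP\|+C\mu(X\setminus Y)^{1/2},
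\]
where $C$ depends on the $\sigma_i$. By Proposition~\ref{prop:T}, we can choose $\sigma_1,\sigma_2,\dots$ successively, independently of $\la$, so that the sum is at most $\frac14+o(1)$. We also require $\sum\sigma_i\le r_0/2$. Thus
\begin{equation}\label{eq:lower}
\|\mathcal Z\bP\|\ge\tfrac34-C\mu(X\setminus Y)^{1/2}-o(1).
\end{equation}
On the other hand, $\|\mathcal Z\bP\|^2\le\|\mathcal Z\|_{\rm HS}^2/m$, because the $\Psi_j$ are orthonormal. We shall prove
\begin{equation}\label{eq:HS}
\|\mathcal Z\|_{\rm HS}^2\lesssim\la^{1/3+\e/2}.
\end{equation}
This gives $\|\mathcal Z\bP\|\to0$, and the proposition then follows from \eqref{eq:lower} and \eqref{eq:Y}.

\subsubsection{Choosing a time interval}
Splitting each $\one_Y$ according to type, we write $\mathcal Z$ as a sum of boundedly many operators
\[
\one_{Y_{\ty_0}}T_1\one_{Y_{\ty_1}}\cdots T_q\one_{Y_{\ty_q}} .
\]
Fix one of them. A \emph{path} is a sequence $g_j=g_{j-1}\omega_j$, where $\omega_j$ is a possible value of a step of size $\sigma_j$. It is \emph{admissible} if $g_j\in Y_{\ty_j}$ for all $0\le j\le q$.

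There is $i_0\le p^2$ such that $\ty_j\le\ty_{i_0}$ whenever $i_0\le j\le i_0+2p$. To find it, start from $0$, and move to an index of larger type within the next $2p$ indices for as long as this is possible. Fewer than $p/2$ moves occur. Put $\ty=\ty_{i_0}$ and $i=i_0-\ty+p/2-2$, so that $0\le i\le q-p$. Define
\[
W=[i\tau-L,\ (i+p)\tau+L]=[(i_0-\ty)\tau,\ (i_0-\ty+2p-4)\tau].
\]

Let $\mathcal O$ be the set of endpoints $g_i$ of admissible initial segments $g_0,\dots,g_i$. Let $\mathcal I$ be the set of starting points of admissible final segments $g_{i+p},\dots,g_q$. Our operator is unchanged if we replace its middle part by
\[
\mathcal Z'=\one_{\mathcal O}\,T_{i+1}\one_{Y_{\ty_{i+1}}}\cdots T_{i+p}\,\one_{\mathcal I}.
\]
The outer factors have bounded norms, so it suffices to estimate $\|\mathcal Z'\|_{\rm HS}$.

\subsubsection{Reduction to a probability}
Choose $g_i$ uniformly in $X$, and take independent steps $\omega_{i+1},\dots,\omega_{i+p}$. We claim that the conditional law of $g_{i+p}$, given $g_i$, has bounded density.

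Freeze all the random parameters in \eqref{eq:step} except the parameter $x$ of the first step and the parameters $t,s$ of the last. By Lemma~\ref{lem:shadow}, with $N=p\tau/2$,
\[
\omega_{i+1}\cdots\omega_{i+p}=a_N\Big(n^-_{(x+y)e^N}\,a_{t+t'}\,n^+_{(s+ze^{-t})e^N}\,n^-_{ue^{-N}}\Big)a_N .
\]
Here $y,z,u=O(\la^{-1/2})$ and $t'=O(1)$ are frozen. Since $e^N\asymp\sqrt\la$, the element in parentheses has a bounded density supported in a fixed compact subset of $G$. This proves the claim.

Let $\mathcal A$ be the event that $g_i,\dots,g_{i+p}$ extends to an admissible path. The kernel of $\mathcal Z'$ is at most $e^{p\tau/2}$ times the transition density restricted to $\mathcal A$. Consequently
\begin{equation}\label{eq:HSP}
\|\mathcal Z'\|^2_{\rm HS}\lesssim\la\,\PP(\mathcal A).
\end{equation}

\subsubsection{Counting orbits}
Lemma~\ref{lem:shadow} provides a point $g^\circ=g_in^-_ya_{-i\tau}$, with $y$ depending only on the steps, such that
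\[
d_{L+\tau}(g^\circ a_{j\tau},g_j)\le r_0,\qquad i\le j\le i+p.
\]
In particular $g^\circ$ is uniformly distributed. On $\mathcal A$, the same lemma applied to an admissible extension provides $g^*$ with $d_{L+\tau}(g^*a_{j\tau},g_j)\le r_0$ for all $0\le j\le q$. Hence $d_W(g^\circ,g^*)\le2r_0$.

Let $t=j\tau+t'$ be an integer, with $0\le t'<\tau$. Call it a \emph{centre} if $g_ja_{t'}$ has a radius, and let $\ell(t)$ be the largest such radius. Put $I_t=[t-\ell(t),t+\ell(t)]$. On $I_t$, the orbit of $g^*$ stays within $4r_0$ of an orbit segment specified by an element of $\mathcal P_{\ell(t)}$. For a set $\mathcal T$ of centres, define
\[
\operatorname{cost}(\mathcal T)=\sum_{t\in\mathcal T}\ell(t)+\Big|W\setminus\bigcup_{t\in\mathcal T}I_t\Big| .
\]

Since $g_{i_0}$ has type $\ty$, there is a centre $t_0\in[i_0\tau,(i_0+1)\tau)$ with $(\ty-1)\tau<\ell(t_0)\le\ty\tau$. The interval $I_{t_0}$ lies in $W$, and it starts within $2\tau$ of the left end of $W$. Let $J$ be the part of $W$ to its right. By the choice of $i_0$, all centres in $J$ have $\ell(t)\le\ty\tau$. At most $2p\eta\tau$ integers of $J$ are not centres.

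Apply Lemma~\ref{lem:cover} to $J$ with $\rho=\ty\tau$, and add $t_0$ to the resulting set. We obtain a set $\mathcal T$ of at most $1+2|W|/\ell_0$ centres, with
\begin{align*}
\operatorname{cost}(\mathcal T)&\le2\tau+\ell(t_0)+\tfrac23\big(|W|-2\ell(t_0)\big)+\tfrac13\ty\tau+p\eta\tau+2\\
&\le\tfrac23|W|+3\tau+p\eta\tau+2 .
\end{align*}

We now record the following data:
\begin{itemize}
\item the centres in $\mathcal T$ and their radii;
\item the corresponding elements of $\mathcal P_{\ell(t)}$;
\item for each uncovered gap $I\subset W$, a $d_I$-ball of radius $r_0$ containing $g^*$, taken from a fixed cover by $\lesssim e^{|I|}$ balls.
\end{itemize}
The centres and radii can be chosen in at most $\exp(C|W|\ell_0^{-1}\log\ell_0)$ ways. Given them, the other data can be chosen in at most $C^{\#\mathcal T+1}e^{(1+\eta)\operatorname{cost}(\mathcal T)}$ ways. Here $C$ depends only on $M$.

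Two points $g^\circ$ with the same data are at $d_W$-distance at most $12r_0$. Each choice of data therefore has probability $\lesssim e^{-|W|}$. Since $|W|=(2-4/p)\log\la+O(p)$, we conclude that
\[
\PP(\mathcal A)\lesssim\la^{-2/3+C(\eta+1/p+\ell_0^{-1}\log\ell_0)}.
\]
Choose $\eta,\ell_0,p$ so that the error in the exponent is at most $\e/2$. Then \eqref{eq:HSP} gives \eqref{eq:HS}.\qed

\section{The covariance at the scale of the wavelength}\label{sec:cov}
\subsection{Light cutoffs}
We now work along a sequence of families with $m\ge\la^{1/3+\e}$. A \emph{light cutoff} is a sequence of smooth functions $b\colon X\to[0,1]$ with two properties:
\begin{itemize}
\item $\supp b\subset\cL\cdot Q(C,e^{-L})$ for a fixed $C$;
\item every fixed product of the fields $H$ and $e^{-L}U_\pm$, applied to $b$, is uniformly bounded.
\end{itemize}
This class is stable under $R(a_t)$ and under averaging over bounded ranges of $t$. There is a light cutoff equal to $1$ on $\cL$: average the indicator of $\cL\cdot Q(1,e^{-L})$ against a smooth probability density adapted to $Q(1,e^{-L})$, and use \eqref{eq:right}.

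For each fixed $C$, we have
\begin{equation}\label{eq:frost}
\int_{Q(C,\delta)}w(gh)\,dh\lesssim\delta^{1+\eta/2},\qquad g\in\supp b,\quad\la^{-1/2}\le\delta\le1 .
\end{equation}
Indeed, put $\delta'=\max(\delta,e^{-L})$. If $\delta'$ is bounded below, the estimate is trivial. Otherwise, $gQ(C,\delta)$ is covered by boundedly many bounded flow translates of a $d_\ell$-ball of radius $r_0$ about a light point, with $e^{-\ell}\asymp\delta'$. By \eqref{eq:w1}, the integral is $\lesssim(\delta')^{1+\eta}$. This is $\lesssim\delta^{1+\eta/2}$ because $p\ge16/\eta$.

In the next statement, $\langle\cdot,\cdot\rangle$ is the pointwise Hermitian product of $\mathbb C^m$.

\begin{proposition}\label{prop:bil}
Let $b$ be a light cutoff, let $b'\in\{1,b\}$, and put $v=bb'|\bP|^2$. Fix $k,l\in\mathbb Z$ and set $n=k-l$.
\begin{enumerate}[(a)]
\item The functions $P_nv$ form a precompact sequence in $L^2(X)$. Every weak limit of the measures $v\,dg$ has an absolutely continuous projection to $M$ and non-atomic conditional measures on the fibres.
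\item The function $\mathcal C=\sqrt\la\,\langle P_k(b'\bP),P_l(b\bP)\rangle$ satisfies $\|\mathcal C-|\vartheta|^2P_nv\|_{L^1(X)}\to0$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:bil}}
For $\alpha\in[-\pi,\pi]$ and words $D,D'$, put
\[
Z^{D',D}_\alpha(g)=\big\langle D'(b'\bP)(gk_\alpha),\,D(b\bP)(g)\big\rangle,\qquad\mathcal E(\alpha)=\sum_{|D|,|D'|\le5}\|Z_\alpha^{D',D}\|_{L^2}^2 .
\]
Write $Z_\alpha$ when both words are empty. Then
\begin{equation}\label{eq:CZ}
\mathcal C=\frac{\sqrt\la}{2\pi}\int_{-\pi}^\pi e^{-ik\alpha}P_nZ_\alpha\,d\alpha .
\end{equation}

\subsubsection{Two bounds on crossing geodesics}
Let
\[
\mathcal F(\alpha)=\sum_{|D|,|D'|\le5}\int_{\supp b}|D\bP(g)|^2\,|D'\bP(gk_\alpha)|^2dg .
\]
Then $\mathcal E\lesssim\mathcal F$. We claim that
\begin{equation}\label{eq:kakeya}
\int_{|\sin\alpha|\le\delta}\mathcal F(\alpha)\,d\alpha\lesssim\delta^{\eta/2}\quad(\la^{-1/2}\le\delta\le1),\qquad\int|\sin\alpha|\,\mathcal E(\alpha)\,d\alpha\lesssim\frac1m .
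\end{equation}
For both bounds, we use that $(t,\alpha,t')\mapsto a_{-t}k_\alpha a_{t'}$ is injective on $0<\alpha<\pi$ and on $-\pi<\alpha<0$, with Jacobian a constant multiple of $|\sin\alpha|$.

By \eqref{eq:w2} and \eqref{eq:w1}, the integrand of $\mathcal F$ is $\lesssim w(ga_t)w(gk_\alpha a_{t'})$ for all $|t|,|t'|\le1$. Average over $t,t'$, and take $ga_t$ as the new variable. By \eqref{eq:frost}, the range $|\alpha|\asymp\delta$ contributes $\lesssim\delta^{-1}\delta^{1+\eta/2}$. In the range $|\alpha|\le\la^{-1/2}$, the second bound in \eqref{eq:w2} and \eqref{eq:frost} give $|D'\bP(gk_\alpha)|^2\lesssim\la^{1/2-\eta/4}$, so this range contributes $\lesssim\la^{-\eta/4}$. Angles near $\pm\pi$ are treated in the same way, since $w(gk_\pi)=w(g)$. Summing over dyadic ranges proves the first bound.

For the second, consider the kernels $\langle D'\bP(g'),D\bP(g)\rangle$. Since the $\pi_j$ are orthogonal, each has squared norm $\lesssim1/m$ in $L^2(X\times X)$. The Sobolev inequality along the flow, in both variables, bounds $|Z_\alpha^{D',D}(g)|^2$ by the squares of finitely many such kernels, evaluated at $(gk_\alpha a_{t'},ga_t)$ and averaged over $|t|,|t'|\le1$. The same change of variables finishes the proof of \eqref{eq:kakeya}.

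Splitting at $|\sin\alpha|=\la^{-1/6}$ and using $m\ge\la^{1/3}$, we deduce
\begin{equation}\label{eq:Etotal}
\int\mathcal E(\alpha)\,d\alpha\lesssim\la^{-\eta/12}.
\end{equation}

\subsubsection{Proof of (a)}
We have $|v|+|Hv|\lesssim\one_{\supp b}(|\bP|^2+|D_0\bP|^2)$. The integral of the right-hand side over any ball of radius $\delta\le1$ in $X$ is $\lesssim\delta^{2+\eta/2}$. For $\delta\ge\la^{-1/2}$, this follows from \eqref{eq:frost} and \eqref{eq:w1}, by translating the ball along the flow. For smaller $\delta$, it follows from the pointwise bound $\la^{1/2-\eta/4}$.

Thus $v$ and $Hv$ have bounded Riesz energies of exponent $2+\eta/4$. As $\dim X=3$, they are bounded in the Sobolev space of order $-(1-\eta/4)/2$. Put $\varrho_\pi=(1+|\kappa_\pi|)^{1/2}$, and denote by a subscript $\pi$ the component of a function in $\pi$. Lemma~\ref{lem:avg} with $\Lambda=1$ gives
\[
\sum_\pi\varrho_\pi^{\eta/4}\|P_nv_\pi\|^2\lesssim1 .
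\]
This proves precompactness. The case $n=0$ gives the absolute continuity of the projection.

Let $\nu$ be a weak limit. Disintegrating it, we get for almost every $g$ a measure $\nu_g$ in the angle $\theta$ such that
\begin{equation}\label{eq:nug}
\int e^{-in\theta}\nu_g(d\theta)=\lim P_nv\,(g)\qquad\text{for all }n,
\end{equation}
the limit being taken in $L^2(X)$. By the Fej\'er kernel bound and \eqref{eq:kakeya}, for each fixed $N\ge1$ and large $\la$,
\[
\frac1N\sum_{|n|<N}\Big(1-\frac{|n|}N\Big)\|P_nv\|^2\lesssim\int\min\big(1,(N\alpha)^{-2}\big)\mathcal F(\alpha)\,d\alpha\lesssim N^{-\eta/2}.
\]
Let $\la\to\infty$ and then $N\to\infty$. Wiener's lemma and Fatou's lemma show that almost every $\nu_g$ has no atoms.

\subsubsection{High frequencies}
Put $s_\alpha=|\sin(\alpha/2)|$ and
\[
\Lambda_\alpha=1+\sqrt\la\,s_\alpha,\qquad H_\alpha=\Ad(k_{\alpha/2})H,\qquad\Omega_\alpha=\frac{\Omega+4\la^2s_\alpha^2}{\la(1+\sqrt\la\,|\sin\alpha|)} .
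\]
We claim that $\Lambda_\alpha^{-1}H_\alpha$ and $\Omega_\alpha$ send each $Z^{D',D}_\alpha$ to a combination, with bounded coefficients, of functions of the same form. The words become longer by at most $1$ and $2$, respectively.

The field $H_\alpha$ acts on the two factors of $Z^{D',D}_\alpha$ as $\cos(\alpha/2)H\pm\sin(\alpha/2)H^\perp$. The two terms $i\la\cos(\alpha/2)$ cancel by conjugation, and $H^\perp=\frac{\sqrt\la}2(D_++D_-)$. This proves the claim for $H_\alpha$.

For $\Omega_\alpha$, write $\Omega=-\la^2+2i\la D_0+D_0^2+\frac\la2(D_+D_-+D_-D_+)$, and use
\[
\Omega\langle A,B\rangle=\langle\Omega A,B\rangle+\langle A,\Omega B\rangle+2\langle HA,HB\rangle+2\langle H^\perp A,H^\perp B\rangle-2\langle\Theta A,\Theta B\rangle .
\]
On the first factor, $H$ and $H^\perp$ are rotated by the angle $\alpha$. The terms of order $\la^2$ add up to $-2\la^2+2\la^2\cos\alpha=-4\la^2s_\alpha^2$. All the other coefficients are $O(\la+\la^{3/2}|\sin\alpha|)$. This proves the claim.

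The operator $\Omega_\alpha$ is a scalar on each $\pi$. Let $\beta_\pi(\alpha)$ be the reciprocal of one plus its modulus. Applying $\Omega_\alpha$ twice, $H_\alpha$ once, and then Lemma~\ref{lem:avg} with $\Lambda=\Lambda_\alpha$, we get
\begin{equation}\label{eq:orth}
\sum_\pi\varrho_\pi\,\Lambda_\alpha^{-1}\beta_\pi(\alpha)^{-4}\,\|P_n(Z_\alpha)_\pi\|^2\lesssim\mathcal E(\alpha).
\end{equation}
For the $\pi$ that contain the weight $n$, the numbers $\kappa_\pi$ are bounded below, and
\begin{equation}\label{eq:beta}
\int\Lambda_\alpha\beta_\pi(\alpha)^4d\alpha\lesssim\la^{-1}(\sqrt\la+\varrho_\pi).
\end{equation}
To check this, first consider $|\alpha|\le\pi/2$. Put $y=2\sqrt\la\,s_\alpha$ and $y_0=\sqrt{(\kappa_\pi)_+/\la}$. Then $\beta_\pi\lesssim(1+|y-y_0|)^{-1}$, $\Lambda_\alpha\lesssim1+y$ and $d\alpha\asymp\la^{-1/2}dy$. So this range contributes $\lesssim\la^{-1/2}(1+y_0)$.

For $|\alpha|\ge\pi/2$, the same bound on $\beta_\pi$ holds with $y=2\sqrt\la\cos(\alpha/2)$ and $y_0=\sqrt{(4\la^2-\kappa_\pi)_+/\la}$. This range therefore contributes $O(1)$, which suffices when $\kappa_\pi\ge\la^2$. When $\kappa_\pi<\la^2$, we have $\beta_\pi\lesssim\la^{-1/2}$ there, and the contribution is $O(\la^{-3/2})$. This proves \eqref{eq:beta}.

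Now apply Cauchy--Schwarz in \eqref{eq:CZ}. By \eqref{eq:orth}, \eqref{eq:beta} and \eqref{eq:Etotal},
\[
\sum_\pi\frac{\varrho_\pi}{\varrho_\pi+\sqrt\la}\,\|\mathcal C_\pi\|^2\lesssim\la^{-\eta/12}.
\]
Let $\delta=\la^{-1/2+\eta/24}$, and let $\mathsf G=\exp(\delta^2(\Omega+2\Theta^2))$ be the heat operator of $X$. On the weight $n$ in $\pi$, the square of the multiplier of $1-\mathsf G$ is
\[
\lesssim\min(1,\delta\varrho_\pi)\lesssim\delta\sqrt\la\,\frac{\varrho_\pi}{\varrho_\pi+\sqrt\la}.
\]
Therefore $\|(1-\mathsf G)\mathcal C\|^2\lesssim\la^{-\eta/24}$. By (a), also $\|(1-\mathsf G)P_nv\|\to0$.

\subsubsection{Low frequencies}\label{sec:low}
It remains to show that $\mathsf G(\mathcal C-|\vartheta|^2P_nv)\to0$ in $L^1$. By duality, it is enough to prove
\begin{equation}\label{eq:low}
\frac{\sqrt\la}{2\pi}\int e^{-ik\alpha}\Big(\int_XaZ_\alpha\,dg\Big)d\alpha-|\vartheta|^2\int_Xav\,dg\longrightarrow0
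\end{equation}
for any sequence of functions $a$ whose derivatives of order $i\ge0$ are $O(\delta^{-i})$.

Use twice the identity $4\la^2s_\alpha^2=-\Omega+\la(1+\sqrt\la|\sin\alpha|)\Omega_\alpha$, each time moving $\Omega$ onto $a$. Since $\delta^{-2}\le\la$ and $\|Z^{D',D}_\alpha\|_{L^1}\lesssim1$, this gives
\begin{equation}\label{eq:dom}
\Big|\int aZ_\alpha\,dg\Big|\lesssim(1+\la\alpha^2)^{-1}.
\end{equation}
By dominated convergence, we may thus consider $\alpha=z/\sqrt\la$ with $z$ fixed. Then $b'(gk_\alpha)=b'(g)+o(1)$ uniformly.

The function $\tilde a=abb'$ is bounded, and $\Lip(\tilde a)=o(\sqrt\la)$. Consider the bounded sesquilinear forms
\[
\mathfrak B(\xi,\xi')=\frac1m\sum_j\int\tilde a\,\iota_j\xi\,\overline{\iota_j\xi'}\,dg
\]
on $L^2(\R)$. By \eqref{eq:profile}, the group elements $n^-_{z/\sqrt\la}$, $n^+_{z/\sqrt\la}$ and $k_{z/\sqrt\la}$ act on profiles by unitary operators that converge strongly, uniformly in $j$. The limits are a translation, the multiplication by $e^{2izy}$, and $V_z=\exp(z(iy+\frac12\partial_y))$, respectively.

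These group elements change $\tilde a$ by $o(1)$ in the uniform norm. So every weak limit of $\mathfrak B$ is invariant under translations and modulations, and is therefore a multiple of the inner product. It follows that
\[
\int aZ_{z/\sqrt\la}\,dg-(V_z\chi,\chi)_{L^2(\R)}\int av\,dg\longrightarrow0 .
\]
This proves \eqref{eq:low} with the constant $\frac1{2\pi}\int(V_z\chi,\chi)\,dz$ in place of $|\vartheta|^2$.

The proof of \eqref{eq:dom} and the subsequent argument use neither the size of the family nor the support of $b$. Taking $m=1$ and $a=b=b'=1$ identifies the constant as $\lim\sqrt\la\,\|P_k\Psi_1\|^2$, which equals $|\vartheta|^2$ by \eqref{eq:theta}.\qed

\begin{remark}\label{rem:lift}
Take $b=b'=1$ and a fixed smooth $a$ of weight $-n$ in \eqref{eq:low}. With \eqref{eq:theta}, we obtain $\int a|\Psi_j|^2-\int a\,e_{j,n}\f_j\to0$. The second integral is the microlocal lift of \cite{Zel87}. Hence a sequence of families equidistributes exactly when $\mu\to dg$ weakly.
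\end{remark}

\section{Proofs of the main results}
Note that $f_g(y)=f(g\exp((y_1H+y_2H^\perp)/\la))$. By \eqref{eq:ladder}, a product of $i$ vector fields applied to any $\f\in\operatorname{span}(\f_j)$ has norm $\lesssim\la^i\|\f\|$. The Sobolev inequality in $y$ therefore gives, for each fixed $k$ and $R$,
\begin{equation}\label{eq:sob}
\int_X\|\f_g\|^2_{C^k(B_R)}\,dg\lesssim\|\f\|^2_{L^2(M)} .
\end{equation}
In particular, the pairs $(g,K_g)$ are tight.

\subsection{Proof of Theorem \ref{thm:limit}}
Let $b$ be a light cutoff. Pass to a subsequence along which $b\mu\to\nu$ and $b^2\mu\to\nu'$ weakly, so that $\nu'\le\nu$. Define $\nu_g$ and $\nu'_g$ by \eqref{eq:nug}.

Put $\mathbf e_k=m^{-1/2}(e_{j,k})_j$. By \eqref{eq:theta}, $\mathbf e_k=\vartheta^{-1}\la^{1/4}P_k\bP+o(1)$ in $L^2$. Given a finitely supported sequence $(z_k)$, let
\[
\mathbf A=\vartheta^{-1}\la^{1/4}\sum_kz_kP_k\bP,\qquad\mathbf A'=\vartheta^{-1}\la^{1/4}\sum_kz_kP_k(b\bP).
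\]
Pointwise, $|\mathbf A|^2\ge2\operatorname{Re}\langle\mathbf A,\mathbf A'\rangle-|\mathbf A'|^2$. By Proposition~\ref{prop:bil}, the right-hand side converges in $L^1(X)$ to $\int|\sum z_ke^{-ik\theta}|^2(2\nu_g-\nu'_g)(d\theta)$. Thus
\begin{equation}\label{eq:gram}
\Big|\sum_kz_k\mathbf e_k(g)\Big|^2\ge\int\Big|\sum_kz_ke^{-ik\theta}\Big|^2\nu_g(d\theta)-o_{L^1}(1).
\end{equation}

Identify $e_{j,k}$ with $e^{-ik\theta}$. By \eqref{eq:ladder}, $H/\la$ and $H^\perp/\la$ converge on trigonometric polynomials to the multiplications by $i\cos\theta$ and $-i\sin\theta$, uniformly in $j$. Hence the function $g\mapsto\f_j(\exp_g(y/\la))$ corresponds, up to $o(1)$ in $L^2$, to $e^{iy\cdot\xi}$, where $\xi=(\cos\theta,-\sin\theta)$. We regard $\nu_g$ as a measure in $\xi$. Approximating these exponentials uniformly by trigonometric polynomials, we deduce from \eqref{eq:gram} that
\[
\sum_{i,i'}t_it_{i'}K_g(y_i,y_{i'})\ge\int\Big|\sum_it_ie^{iy_i\cdot\xi}\Big|^2\nu_g(d\xi)-o_{L^1}(1)
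\]
for any finitely many $y_i\in\R^2$ and $t_i\in\R$.

The law of $g$ does not depend on $\la$, so by Lusin's theorem this inequality passes to the local limit. Using rational $y_i$ and $t_i$, we obtain almost surely
\begin{equation}\label{eq:dominate}
K(y,y')\succeq\int\cos\big(\xi\cdot(y-y')\big)\nu_g(d\xi).
\end{equation}
Choose $b=1$ on $\cL$. Then $\nu(X)\ge c$ by Proposition~\ref{prop:light}, and the $\nu_g$ are non-atomic by Proposition~\ref{prop:bil}. This proves (a).

For (b), Remark~\ref{rem:lift} gives $\mu\to dg$. Hence $\nu=h\,dg$, with $0\le h\le1$ and $\int h\ge c$. For fixed $T>0$, the function $b_T=T^{-1}\int_0^TR(a_t)b\,dt$ is again a light cutoff. Since $\Lip(b)=o(\sqrt\la)$, Lemma~\ref{lem:inv} gives
\[
b_T\mu\to h_T\,dg,\qquad h_T=\frac1T\int_0^TR(a_t)h\,dt .
\]
So \eqref{eq:dominate} holds, for the same $K$, with $\nu_g(d\theta)=h_T(gk_\theta)\,d\theta/2\pi$. The geodesic flow is ergodic, so $h_T\to\int h$ in $L^2(X)$ as $T\to\infty$. This proves (b).\qed

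\subsection{Proof of Theorem \ref{thm:nodal}}
We first observe a support property. Let $\nu$ be a nonzero non-atomic measure on $S^1$, and let $F$ be the Gaussian field with covariance $\int\cos(\xi\cdot(y-y'))\,\nu(d\xi)$. Then $\psi$ belongs to the support of $F$ in $C^k(B_R)$.

Indeed, this support is a closed linear subspace. Suppose that a real continuous functional $\mathsf T$ annihilates it. Then the real-analytic function $\xi\mapsto\mathsf T(e^{i\xi\cdot y})$ vanishes on the infinite set $\supp\nu$, and hence on all of $S^1$. Taking Fourier coefficients, we see that $\mathsf T$ annihilates every mode $J_n(r)e^{in\theta}$. The Fourier--Bessel series of $\psi$ converges in $C^k(B_R)$, so $\mathsf T\psi=0$. The Hahn--Banach theorem gives the claim.

Now define
\[
\Phi(F)=\max\big(0,\,1-\delta^{-1}\|F-\psi\|_{C^k(B_R)}\big),\qquad\Xi=\int_X\Phi(f_g)\,dg .
\]
The variable $\Xi$ is a lower bound for the measure of the set \eqref{eq:inverse}. We claim that $\E\Xi\ge2c'>0$ for all large $\la$ and all families with $m\ge\la^{1/3+\e}$.

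If not, there is a sequence of such families with $\la\to\infty$ and $\E\Xi\to0$. Let $(g,K)$ be a local limit. The mean of $\Phi$ under a centred Gaussian law is a bounded continuous function of the covariance in the $C^\infty$ topology. So the mean of $\Phi$ under the law with covariance $K$ vanishes almost surely.

However, Theorem~\ref{thm:limit}(a) shows that with positive probability this is the law of $F+F'$, where $F$ is as above and $F'$ is an independent smooth centred Gaussian field. The support of $F$ contains $\psi$, and that of $F'$ contains $0$. The mean of $\Phi$ is then positive, a contradiction.

By \eqref{eq:sob}, $\Xi$ is an $O(m^{-1/2})$-Lipschitz function of $(\gamma_1,\dots,\gamma_m)$. Gaussian concentration gives $\PP\{\Xi<c'\}\le e^{-c''m}$. After decreasing $c'$, this is the second statement.

For the first, take $\psi(y)=J_0(|y|)$, $R=4$, $k=0$ and $\delta=1/3$. Since $J_0(4)<-0.39$, every $g$ in the set \eqref{eq:inverse} satisfies $f_g(0)>0$ and $f_g<0$ on $\partial B_4$. The base point of $g$ then lies in a nodal domain of area $O(\la^{-2})$. Such domains cover an area at least $c'$, so their number is at least a constant times $\la^2$.\qed

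\subsection{Proof of Corollary \ref{cor:windows}}
Put $\e=(2/3-\beta)/2$. There are $O(T^{1+\beta})$ windows below $T$. Those with fewer than $t_n^{1/3+\e}$ frequencies contain in total $O(T^{2-\e})$ frequencies, and we discard them. By Weyl's law, this removes a subset of the spectrum of density zero.

By quantum ergodicity \cite{Zel87}, the microlocal lifts of an orthonormal eigenbasis converge to $dg$ outside an exceptional set of indices of density zero. Let $\e_n\to0$ slowly enough. Then the windows in which the proportion of exceptional indices exceeds $\e_n$ also contain a subset of density zero, and we discard these too. The remaining families equidistribute and satisfy $m\ge\la^{1/3+\e}$, with $\la=t_n$. Both theorems apply to them.\qed

\appendix
\section{Auxiliary lemmas}
The first lemma is the source of the exponent $1/3$.

\begin{lemma}[Covering]\label{lem:cover}
Let $J$ be a compact interval, and let $\rho\ge\ell_0\ge1$. Suppose that all but $N$ of the integers $t\in J$ are \emph{centres}, each carrying an interval $I_t=[t-\ell(t),t+\ell(t)]$ with $\ell_0\le\ell(t)\le\rho$. Then there is a set $\mathcal T$ of at most $2|J|/\ell_0$ centres such that
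\[
\sum_{t\in\mathcal T}\ell(t)+\Big|J\setminus\bigcup_{t\in\mathcal T}I_t\Big|\le\frac23|J|+\frac{\rho+N}3+2 .
\]
\end{lemma}
\begin{proof}
Keep only the centres at distance at least $\rho/2$ from both ends of $J$. Let $U$ be the union of the corresponding sets $I_t\cap J$. Take a minimal subfamily of these sets with the same union, and number it from left to right.

By minimality, only consecutive members can overlap, and at most one member contains a given endpoint of $J$. Each member has length at least $\ell_0$, so there are at most $2|J|/\ell_0$ of them.

Select all the members, or the odd ones, or the even ones, each option with probability $1/3$. The quantity to be bounded charges $1/2$ per unit length to each selected interval $I_t$, and $1$ per unit length to the uncovered part of $J$. The expected charge per unit length is as follows:
\begin{itemize}
\item at a point of $J$ lying in exactly one member, $\frac23\cdot\frac12+\frac13\cdot1=\frac23$;
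\item at a point lying in two members, $\frac13\cdot1+\frac23\cdot\frac12=\frac23$;
\item at a point of $J\setminus U$, $1$;
\item on a part of an interval protruding from $J$, $\frac23\cdot\frac12=\frac13$.
\end{itemize}
The expected total is therefore $\frac23|J|+\frac13(|J\setminus U|+E)$, where $E$ is the total protruding length.

Consider the margin of length $\rho/2$ at one end of $J$. If a member protrudes there, it does so by at most $\rho/2$, and it covers the whole margin. So each end contributes at most $\rho/2$ to $|J\setminus U|+E$. Outside the margins, the uncovered length is at most $N+2$. One of the three options does at least as well as the expectation.
\end{proof}

\begin{lemma}[Shadowing]\label{lem:shadow}
Let $\omega_1,\dots,\omega_n$, with $n\le q$, be values of steps of sizes $\sigma_1,\dots,\sigma_n$. There is $y=O(\la^{-1/2})$, depending only on these steps, such that for $0\le j\le n$
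\[
\omega_1\cdots\omega_j=n^-_y\,a_{j\tau+t_j}\,n^+_{s_j}\,n^-_{u_j},
\]
where $|t_j|\le\sum\sigma_i+o(1)$, $s_j,u_j=O(\la^{-1/2})$ and $u_n=0$. In particular, if $\sum\sigma_i\le r_0/2$ and $\la$ is large, then for every $g\in X$
\[
d_{L+\tau}\big(g\omega_1\cdots\omega_j,\ gn^-_ya_{j\tau}\big)\le r_0 .
\]
\end{lemma}
\begin{proof}
We use the identity $n^+_sn^-_u=n^-_{u/(1+su)}\,a_{2\log(1+su)}\,n^+_{s/(1+su)}$. Starting from $y_n=0$, it allows us to solve
\[
\omega_jn^-_{y_j}=n^-_{y_{j-1}}\,a_{\tau+t'_j}\,n^+_{s'_j}
\]
by backward induction, with $y_{j-1},s'_j=O(\la^{-1/2})$ and $|t'_j|\le\sigma_j+O(\la^{-1})$. Multiply these relations, and move the factors $n^+$ to the right; this contracts their parameters. We obtain the formula with $y=y_0$ and $u_j=-y_j$. The last assertion follows from $e^{L+\tau}=o(\sqrt\la)$.
\end{proof}

\begin{lemma}[Averaging]\label{lem:avg}
Fix $n\in\mathbb Z$. For every irreducible $\pi\subset L^2(X)$, every smooth $v\in\pi$ and every $\Lambda\ge1$,
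\[
\|P_nv\|^2\lesssim\varrho_\pi^{-1}\sum_{|k-n|\le\varrho_\pi}\Big(\Lambda\|P_kv\|^2+\Lambda^{-1}\|P_kHv\|^2\Big).
\]
The same holds with $\Ad(k_\theta)H$ in place of $H$, uniformly in $\theta$.
\end{lemma}
\begin{proof}
Write $\varrho=\varrho_\pi$. The inequality is trivial if $\varrho\le C_n\Lambda$, or if $\pi$ does not contain the weight $n$. For $C_n$ large, the remaining representations have $\kappa_\pi>1/4$. In the basis \eqref{eq:ladder},
\[
(Hv)_k=\tfrac i2\big(c_{k-1}v_{k-1}+c_kv_{k+1}\big).
\]
For $|k-n|\le\varrho$, we have $c_k\asymp\varrho$ and $c_k/c_{k-1}=1+O(1/\varrho)$. Iterating, we find that for $1\le j\le\varrho/(4\Lambda)$,
\[
|v_n|\lesssim|v_{n+2j}|+\varrho^{-1}\sum_{n<k<n+2j}|(Hv)_k| .
\]
Square, apply Cauchy--Schwarz to the sum, and average over $j$. The last assertion follows by conjugating with $R(k_\theta)$, which preserves weights.
\end{proof}

\end{document}
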